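\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\SW}{\operatorname{SW}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\Sign}{\operatorname{Sign}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Res}{\operatorname{Res}}
\begin{document}
\title{Exotic $K3$ surfaces without periodic diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We construct infinitely many smooth structures on the $K3$ surface for which no nontrivial finite group acts smoothly and effectively. The main tool is a quadratic relation among equivariant Seiberg-Witten invariants.
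\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a homotopy $K3$ surface, that is, a smooth $4$-manifold homeomorphic to the $K3$ surface. It has locally linear actions of every odd prime order \cite{E1}. X.~Liu and N.~Nakamura \cite{LN} found a locally linear $\Z/3$-action which is unsmoothable for infinitely many smooth structures. We show that one smooth structure can exclude all actions of all finite groups at once.

\begin{Theorem}\label{thm:main0}
There exist infinitely many pairwise non-diffeomorphic homotopy $K3$ surfaces on which no nontrivial finite group acts smoothly and effectively.
\end{Theorem}

A more precise statement needs some notation. Let $G=\Z/p$ with $p$ prime, fix a generator $g$, and put $\zeta=\exp(2\pi\sqrt{-1}/p)$. Let $\C_j$ be the representation of weight $j\in\F_p$. We identify a $\Spin^c$-structure $W=W^+\oplus W^-$ on $X$ with its class $c_1(W)\in 2H^2(X;\Z)$.

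Suppose that $p$ is odd, that $G$ acts smoothly on $X$, and that the action is lifted to $W$. If the tangent weights at a fixed point $P$ are $(a,b)$, put $s_P=a+b$. This is well defined up to sign, and the two weights of $W^+_P$ differ by $s_P$. We call the lift {\it adapted} if $G$ fixes a nonzero vector of $W_P^+$ for every $P\in X^G$. Equivalently, $\det W_P^+$ has weight $\pm s_P$ for every $P$.

Theorem \ref{thm:main0} is a consequence of the second assertion below.

\begin{Theorem}\label{thm:main}
The following hold.
\begin{enumerate}
\item Let $p$ be odd, and let $G$ act smoothly on a homotopy $K3$ surface $X$ and trivially on $H^+(X;\R)$. Let $v$ be a vertex of the convex hull of
$$\{c\in H^2(X;\Z)^G \mid \SW_X(c)\not\equiv0 \bmod p\}.$$
Then the action has an adapted lift to the $\Spin^c$-structure $v$.
\item Infinitely many homotopy $K3$ surfaces obtained from the standard one by knot surgeries have no diffeomorphism of prime order.
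\end{enumerate}
\end{Theorem}

\begin{Remark}
On these manifolds every nontrivial locally linear finite group action is unsmoothable, and every Riemannian metric has trivial isometry group. The existence of a closed simply connected manifold without finite symmetries is an old problem; see \cite{P}. Theorem \ref{thm:main0} settles its smooth version in dimension $4$. We know of no earlier simply connected example in this dimension.
\end{Remark}

\begin{Remark}
The closest earlier work is by W.~Chen and S.~Kwasik \cite{CK}. On their exotic $K3$ surfaces, smooth actions of prime order $p>7$ are homologically trivial. They leave open whether such actions exist, as well as the actions of small order. We borrow their idea of controlling $H^2(X)$ through an isotropic lattice of basic classes. D.~Baraglia \cite{B2} studies actions on $K3$ which are assumed to preserve an almost complex structure with $c_1=0$. The assertion (1) produces an invariant almost complex structure along the fixed set, with no assumption of this kind.
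\end{Remark}

\begin{Remark}
The assertion (1) comes from a moduli space of $U(2)$-monopoles with two spinors. Localization on a space of nonabelian monopoles is due to Pidstrigach-Tyurin \cite{PT}, Okonek-Teleman \cite{OT} and Feehan-Leness \cite{FL1,FL2}. With several spinors one expects a loss of compactness \cite{HW}. We avoid it by a large perturbation in the manner of Taubes \cite{T}. The use of blow-ups to reach the one-instanton term is suggested by Nakajima-Yoshioka \cite{NY}. We use no gluing theorem for nonabelian monopoles.
\end{Remark}

\section{A quadratic relation}\label{sec:rel}

In this section $p$ is odd and cohomology has coefficients in $\F_p$. Let $Z$ be a closed simply connected oriented $4$-manifold with $b_+=3$. Suppose that $G$ acts smoothly on $Z$ and trivially on $H^+(Z;\R)$.

Let $\epsilon=c_1(\C_1)\in H^2(BG)$. For a virtual representation $V=\sum v_j\C_j$, put $Q_V(x)=\prod_j(x+j\epsilon)^{v_j}$. For an equivariant $\Spin^c$-structure $W$, write $Q_W$ for $Q_{\ind_G D_W}$. The equivariant Seiberg-Witten invariant of $W$ is a homogeneous $\F_p[\epsilon]$-linear map $\F_p[\epsilon,x]\to\F_p[\epsilon]$. Everything below is homogeneous, so we put $\epsilon=1$ and regard the invariant as a linear map $\Phi_W\colon\F_p[x]\to\F_p$. We recall the properties that we need.

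\begin{Theorem}[{\cite[\S1, in particular Theorems 1.1, 1.9, 1.11]{B1}}]\label{thm:B}
Let $2d$ be the expected dimension of the moduli space for $W$.
\begin{enumerate}
\item Let $B=S^{2N+1}/G$. The class $\Phi_W(x^m)\epsilon^{m-d}\in H^*(B)$ is the push-forward of $x^m$ from the Seiberg-Witten moduli space of the family $\mathcal Z=S^{2N+1}\times_GZ\to B$. We have $\Phi_W(x^m)=0$ for $m<d$, and $\Phi_W(x^d)\equiv\SW_Z(W)$ if $d\geq0$.
\item Only finitely many classes $c_1(W)$ have $\Phi_W\neq0$.
\item There are $n_j\in\F_p$ such that $\Phi_W(f)=\sum_j n_j\Res_{x=-j}\dfrac{(x+j)f(x)}{Q_W(x)}\,dx$.
\item Let $W'$ be an equivariant extension of $W$ to an equivariant blow-up of $Z$ at a fixed point. If $\ind_GD_{W'}=\ind_GD_W-V$ for a genuine representation $V$, then $\Phi_{W'}(f)=\Phi_W(Q_Vf)$.
\end{enumerate}
\end{Theorem}

A change of the lift only translates $x$. We say that $c_1(W)$ is {\it $G$-basic} if $\Phi_W\neq0$.

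Fix equivariant $\Spin^c$-structures $W_1,W_2$. For $\lambda\in H^2(Z;\Z)^G$, choose equivariant line bundles $L_1,L_2$ with $c_1(L_1)=-c_1(L_2)=\lambda$. Put $\Phi_i^\lambda=\Phi_{W_i\otimes L_i}$. Let $\mathfrak d$ be the $G$-index of $d^*+d^+$ twisted by $L_1\otimes L_2^{-1}$, and define
\begin{equation}\label{eq:Y}
Y_\lambda(u)=(\Phi_1^\lambda\otimes\Phi_2^\lambda)\left[\frac1{Q_{\mathfrak d}(x_1-x_2-u)\,Q_{W_1\otimes L_2}(x_2+u)\,Q_{W_2\otimes L_1}(x_1-u)}\right].
\end{equation}
Here the bracket is expanded in powers of $u^{-1}$, and $\Phi_i^\lambda$ acts on $x_i$. By Theorem \ref{thm:B}(3), $Y_\lambda$ is a rational function of $u$. It does not depend on the choice of $L_1,L_2$.

\begin{Theorem}\label{thm:rel}
Let $k$ be an integer. Suppose that $\Phi_1^\lambda=0$ or $\Phi_2^\lambda=0$ for every invariant $\lambda$ with $\lambda^2>-k$. Then the sum of $Y_\lambda(u)$ over the invariant $\lambda$ with $\lambda^2=-k$ is a polynomial in $u$.
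\end{Theorem}

The proof occupies the rest of this section.

\subsection*{The equations}
Fix an invariant metric, invariant $\Spin^c$-connections on $W_1,W_2$, and a nonzero harmonic form $\omega\in\sqrt{-1}\,\Omega^+$. The form $\omega$ is invariant. A {\it configuration} consists of a point of $B$, a unitary connection $A$ on a rank $2$ bundle $E$ with $c_1(E)=0$ over the corresponding fiber of $\mathcal Z$, and $\phi=(\phi_1,\phi_2)$ with $\phi_i\in\Gamma(W_i^+\otimes E)$. We use the usual Sobolev completions and divide by the full unitary gauge group. For $r>0$, consider
\begin{equation}\label{eq:mon}
D_A\phi_i=\psi_i,\qquad F_A^+=\mu(\phi)-r\omega\otimes1+\nu .
\end{equation}
Here $\mu(\phi)=\mu(\phi_1)+\mu(\phi_2)\in\Omega^+(\mathfrak u(E))$ is the usual quadratic term. Its sign is such that the Weitzenb\"ock formula contains a positive multiple of $\langle F_A^+,\mu(\phi)\rangle$. The circle acts by scaling $\phi_1$. We now describe the perturbations $\psi_i$ and $\nu$.

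Put $R_A=(1+\nabla_A^*\nabla_A)^{-1}$. A {\it test section of type $i$} is a section of $E$ obtained from sections $R_A^2\langle\phi_i,\kappa\rangle$, with $\kappa\in\Gamma(W_i^+)$, by finitely many additions, applications of $R_A$, and multiplications by functions. The spinors $\kappa$ and the functions are fixed smooth data on $\mathcal Z$. Test sections depend smoothly and gauge equivariantly on the configuration. By Kato's inequality, each is bounded in $L^\infty$ by $C\|\phi_i\|_{L^2}$, with $C$ independent of $A$.

Let $E_i\subset E$ be the smallest parallel subbundle such that $\phi_i\in\Gamma(W_i^+\otimes E_i)$. The test sections of type $i$ span $E_i$ at every point. Indeed, the projection onto their $L^2$-closure commutes with functions and with $R_A$. It therefore commutes with $\nabla_A^*\nabla_A$ and with $\nabla_A$, so it is the projection onto $L^2(E_i)$. Applying $R_A^2$ shows that the test sections are $C^0$-dense in $\Gamma(E_i)$.

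Call a configuration {\it nondegenerate} if $E_1,E_2\neq0$ and $E_1+E_2=E$. Equivalently, $\xi_1\wedge\xi_2\not\equiv0$ for some test sections $\xi_i$ of type $i$. The gauge group acts freely on such configurations. The gauge class of one is fixed by the circle if $E_1\perp E_2$, and we then call it {\it split}. On the other nondegenerate classes the circle acts freely.

Let $\xi_i,\xi_i'$ be test sections of type $i$, and put $m=\langle\xi_1,\xi_2\rangle_{L^2}$. Let $\sigma,\sigma'$ be sections of the form $|m|^2\xi_1'$ or $m\xi_2'$. We allow the terms
$$\beta_1\otimes\sigma\ \text{ in }\psi_1,\qquad \beta_2\otimes\bar m\sigma\ \text{ in }\psi_2,\qquad \eta\otimes(\sigma\sigma'^*-\sigma'\sigma^*)\ \text{ in }\nu,$$
where $\beta_i\in\Gamma(W_i^-)$ and $\eta\in\Omega^+$ are data on $\mathcal Z$. These terms are circle equivariant and vanish at split configurations. At any other nondegenerate configuration, the sections $\sigma$ span $E$ at every point, so the terms span a dense subspace of the target of \eqref{eq:mon}. By the Sard-Smale theorem, a generic rapidly convergent sum of them makes all non-split nondegenerate solutions regular, for all values of $c_2(E)$. We also change the connections on $W_1$ and $W_2$ by independent small generic $1$-forms on $\mathcal Z$.

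\subsection*{Compactness}
We give the set of solutions with $c_2(E)\leq k$ the Uhlenbeck topology {\it with the bubble points forgotten}. It is the quotient of the usual space of ideal solutions by a closed equivalence relation.

\begin{Lemma}\label{lem:cpt}
Let $\psi_i,\nu$ be finite or rapidly convergent sums of polynomial expressions in test sections. The solutions with $c_2(E)\leq k$ and $\|\phi\|_{L^2}\leq K$ form a compact metrizable space, in which finitely many values of $c_2$ occur. Nondegeneracy is an open condition. The same holds for compact families of perturbations.
\end{Lemma}
\begin{proof}
The perturbations are uniformly bounded in $L^\infty$. Pair the Weitzenb\"ock formula with $|\phi|^{2n}\phi$ and integrate by parts. The quartic term $|\mu(\phi)|^2$ has the favorable sign, so
$$\int|\phi|^{2n}|\nabla_A\phi|^2\leq C(n+1)^2\int|\phi|^{2n}(1+|\phi|^2).$$
Moser iteration bounds $\phi$ in $L^\infty$, and hence also $F_A^+$. The Chern-Weil formula then bounds $c_2$ from below and $\|F_A\|_{L^2}$ from above.

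Uhlenbeck's theorems now apply as in \cite{FL1} and, for perturbations bounded only in $L^\infty$, as in \cite[\S3]{K}. After gauge transformations, a subsequence converges weakly in $L^q_{1,\mathrm{loc}}$, for all $q$, away from finitely many points. The limit extends to a bundle whose $c_2$ is smaller by the number of bubbles, counted with multiplicity.

If $\sigma_n\to\sigma$ in $L^2$, then $R_{A_n}\sigma_n$ is bounded in $L^2_1$. Any limit solves $(1+\nabla_A^*\nabla_A)\xi=\sigma$ off a finite set, and hence everywhere, since points have zero capacity. Thus the test sections converge in every $L^q$ with $q<\infty$. It follows that the limit solves \eqref{eq:mon}, and it is smooth by bootstrapping. It also follows that $\xi_1\wedge\xi_2\not\equiv0$ is an open condition.
\end{proof}

There is no a priori bound on $\|\phi\|_{L^2}$. The following gap replaces it.

\begin{Lemma}\label{lem:gap}
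There is a constant $C$ with the following property for all large $r$. If a solution of \eqref{eq:mon} satisfies $|\psi_i|,|\nu|\leq1$ and $\|\phi\|_{L^2}^2\leq r^{3/2}$, then it is nondegenerate and $\|\phi\|_{L^2}^2\leq Cr$.
\end{Lemma}
\begin{proof}
Since $c_1(E)=0$, the form $F_A^+$ is $L^2$-orthogonal to $\omega\otimes1$. So the Weitzenb\"ock formula gives
\begin{equation}\label{eq:energy}
\|\nabla_A\phi\|_{L^2}^2+\|\mu(\phi)-r\omega\otimes1\|_{L^2}^2\leq C(\|\phi\|_{L^2}^2+1).
\end{equation}
Fix a small $\delta>0$. Let $U$ be the set where $|\mu(\phi)-r\omega\otimes1|<\delta r|\omega|$.

At a point of $U$, decompose $W_1^+$ and $W_2^+$ into the eigenlines of $\omega$. Then $\phi$ becomes a pair of maps $\alpha,\beta\colon\C^2\to E$, whose $i$-th columns are the components of $\phi_i$. Up to constant factors, the components of $\mu(\phi)$ are $\alpha\alpha^*-\beta\beta^*$ along $\omega$ and $\alpha\beta^*$ orthogonal to $\omega$. Hence $\alpha\alpha^*\geq C^{-1}r|\omega|$. So $\alpha$ is invertible, and $|\beta|\leq|\alpha^{-1}||\alpha\beta^*|\leq C(r|\omega|)^{1/2}$. It follows that $|\phi|^2\leq Cr$ on $U$, and that the solution is nondegenerate if $U\neq\emptyset$.

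By \eqref{eq:energy}, $\int_{Z\setminus U}|\omega|^2\leq Cr^{-1/2}$. The zero set of $\omega$ has measure zero. Therefore $\operatorname{vol}(Z\setminus U)\to0$ as $r\to\infty$, uniformly in the solution. By the Kato and Sobolev inequalities and \eqref{eq:energy},
$$\int_{Z\setminus U}|\phi|^2\leq\operatorname{vol}(Z\setminus U)^{1/2}\|\phi\|_{L^4}^2\leq o(1)(\|\phi\|_{L^2}^2+1).$$
This proves the lemma.
\end{proof}

Fix a large $r$ such that $r\omega$ is not the harmonic self-dual part of the curvature of a line bundle. Take the perturbations small. Let $\mathcal N$ be the space of solutions with $c_2(E)\leq k$ and $\|\phi\|^2_{L^2}\leq r^{3/2}$. By the two lemmas, $\mathcal N$ is compact, is open in the space of all solutions with $c_2\leq k$, and consists of nondegenerate solutions.

A split solution is a pair of Seiberg-Witten solutions for $W_1\otimes L_1$ and $W_2\otimes L_2$, where $E=L_1\oplus L_2$. Conversely, any such pair has $|\phi|^2\leq Cr$ by the maximum principle. Hence the fixed set of $\mathcal N$ is a finite disjoint union of compact pieces $F_\lambda$. They are indexed by the $G$-orbits of classes $\lambda=c_1(L_1)$ with $\lambda^2\geq-k$.

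If $\lambda$ is not invariant, the map $F_\lambda\to B$ lifts to $S^{2N+1}$. If $\lambda$ is invariant, then $F_\lambda=M_1\times_BM_2$, where $M_i$ is the moduli space which computes $\Phi_i^\lambda$. Our choice of $1$-forms makes $M_1$, $M_2$ and their fiber product regular.

\subsection*{Localization}
Lowering $c_2(E)$ by one lowers the index of $d_A^*+d_A^+$ by $8$, and raises the real index of each Dirac operator by $2$. Thus the quotient $\mathcal N^*$ of the free part of $\mathcal N$ consists of an open manifold of some dimension $n$, and strata of dimensions $n-4,n-8,\dots$. The open stratum is oriented by \cite{D}, since $p$ is odd.

We use \v Cech cohomology with compact supports. The group $H_c^n(\mathcal N^*)$ equals that of the open stratum, so integration is defined on it. Let $F$ be the fixed set and $u$ the generator of $H^2(BS^1)$. Define
$$\Res\colon H^*_c(F)[u]\longrightarrow H_c^{*+1}(\mathcal N^*)\longrightarrow\F_p$$
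as the connecting homomorphism of $(\mathcal N,F)$ in equivariant cohomology, followed by integration. This definition applies to any locally compact circle space with the same kind of stratification. It is unchanged on passing to an invariant open neighborhood of $F$. Since $\mathcal N$ is compact, the connecting homomorphism kills classes pulled back from $B\times BS^1$. Hence
\begin{equation}\label{eq:sum}
\sum_\lambda\Res_{F_\lambda}(\theta u^m)=0\qquad(\theta\in H^*(B),\ m\geq0).
\end{equation}

\begin{Lemma}\label{lem:van}
If $\lambda$ is invariant and $\Phi_1^\lambda=0$ or $\Phi_2^\lambda=0$, then $\Res_{F_\lambda}(\theta u^m)=0$.
\end{Lemma}
\begin{proof}
We may suppose that $\Phi_1^\lambda=0$. Let $\mathcal C\to B$ be the bundle of gauge classes of abelian configurations for $W_1\otimes L_1$ with nonzero spinor. Its fiber has the homotopy type of $\C P^\infty$, so $H^*(\mathcal C\times_BM_2)=H^*(M_2)[x]$. Every power of $x$ pushes forward to zero from $F_\lambda$ to $M_2$. Therefore $F_\lambda$ is null-homologous mod $p$ in $\mathcal C\times_BM_2$. It is already so in a compact set $K\supset F_\lambda$ of smooth configurations.

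Choose test sections $\xi_1,\dots,\xi_l$ of type $1$ which have no common zero for any configuration in $K$. For data $w=(\beta_1,\dots,\beta_l,\eta)$ on $\mathcal Z$, add $\sum\beta_j\otimes\xi_j$ to $\psi_1$, and add $\sqrt{-1}\,\eta\otimes\sum\xi_j\xi_j^*$ to $\nu$. On split configurations this changes only the first abelian equation. Since we can divide by $\sum|\xi_j|^2$, it can change that equation arbitrarily. So each $z\in K$ is a solution for some parameter $w(z)$, which we can take continuous in $z$ and zero on $F_\lambda$.

Choose a finite dimensional space $\mathcal W$ of parameters such that the linearized abelian equations, including variations in $\mathcal W$, are surjective at every $(z,w(z))$. Enlarge $\mathcal W$ until the $w(z)$ are uniformly close to their projections to $\mathcal W$. Let $F'$ be the regular part of the space of split solutions of class $\lambda$, parametrized by $\mathcal W$. The implicit function theorem deforms $K$ into $F'$, keeping $F_\lambda$ fixed. Thus $F'$ is an oriented manifold, $F_\lambda$ is its regular fiber over $0\in\mathcal W$, and $F_\lambda$ is null-homologous in $F'$.

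Now take all nondegenerate solutions with $c_2\leq k$ parametrized by $\mathcal W$, with no bound on $\phi$. Make the free strata regular by a further perturbation which vanishes over $0$ and on split configurations. Abelian solutions do not bubble, so $F'$ is open in the fixed set. Delete the fixed points outside $F'$, and the solutions over $0$ outside $\mathcal N$. Both deleted sets are closed. By Lemma \ref{lem:cpt}, we obtain a locally compact space $\mathcal N'$ with fixed set $F'$. Its fiber over $0$ is an open neighborhood of $F_\lambda$ in $\mathcal N$.

For any locally compact space over $\mathcal W$, the inclusion of the fiber over $0$ has a Gysin map $i_!$ in cohomology with compact supports. It is a composite of connecting homomorphisms and extensions by zero, associated with a flag of half-spaces in $\mathcal W$. So it commutes up to sign with the connecting homomorphism in $\Res$. On the open stratum and on $F'$ it is the usual Gysin map. Therefore
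$$\Res_{F_\lambda}(\theta u^m)=\pm\Res_{F'}(\theta u^m\cdot i_!1).$$
The class $i_!1\in H_c^*(F')$ is Poincar\'e dual to $[F_\lambda]=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rel}]
Take $\theta$ of positive degree in \eqref{eq:sum}. It vanishes on $S^{2N+1}$, so the non-invariant classes contribute nothing. By Lemma \ref{lem:van}, neither do the invariant classes with $\lambda^2>-k$.

If $\lambda^2=-k$, then $F_\lambda$ lies in the open part of $\mathcal N$ where $c_2=k$. There we have an ordinary equivariant Kuranishi model. It is a section of a bundle $\Xi$ over a bundle $\Theta\to F_\lambda$, transverse away from $F_\lambda$, where $\Theta-\Xi$ is the index of the off-diagonal part of the linearization. As in \cite{FL2}, $\Res_{F_\lambda}(\theta u^m)$ is, up to sign, the coefficient of $u^{-1}$ in $\int_{F_\lambda}\theta u^m e(\Xi)/e(\Theta)$.

Up to a compact operator, the off-diagonal part is the sum of $d^*+d^+$ on $L_1\otimes L_2^{-1}$ and the Dirac operators of $W_1\otimes L_2$ and $W_2\otimes L_1$. Since $b_1(Z)=0$, their index bundles are their $G$-indices tensored with line bundles. These line bundles have equivariant Chern classes $x_1-x_2-u$, $x_2+u$ and $x_1-u$. Thus $e(\Xi)/e(\Theta)$ is the bracket in \eqref{eq:Y}, and it pushes forward to $Y_\lambda(u)$ on $B$.

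By Donaldson's comparison of orientations at reducible connections \cite[\S3]{D}, the sign depends on $\lambda$ only through $(-1)^{\lambda^2}$. So it is the same for all our terms. Taking $N$ large and using Poincar\'e duality on $B$, we see that the coefficient of $u^{-m-1}$ in $\sum Y_\lambda$ vanishes for every $m\geq0$.
\end{proof}

\section{The proof of the assertion (1)}\label{sec:proof1}

Let $X$ and $G$ be as in the assertion (1). There is a fixed point, because $p$ does not divide $\Sign(X)=-16$. We will apply Theorem \ref{thm:rel} to equivariant blow-ups of $X$.

Let $P$ be a fixed point, not necessarily isolated. Choose linear complex coordinates at $P$ with weights $(a,b)$, where $a\neq0$, and put $s=a+b$. Near $P$, an equivariant $\Spin^c$-structure $W$ is the canonical one twisted by a line bundle of some weight $y$. So $W_P^+$ has the weights $y$ and $y+s$.

Blow up $P$, and let $e$ be the exceptional curve. Let $\hat W$ be the extension of $W$ given by the canonical structure and the pull-back of this line bundle. By excision, changes of indices can be computed with holomorphic Euler characteristics. The exact sequences of the divisor $e$ give $\ind_GD_{\hat W(me)}=\ind_GD_W-V_m$, where $V_m$ is a genuine representation and
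\begin{equation}\label{eq:V}
V_0=V_1=0,\qquad V_{-1}=\C_y,\qquad V_2=\C_{y+s}\subset V_3 .
\end{equation}
On a complex surface, the index of $d^*+d^+$ twisted by $L$ is $-\chi(L)-\chi(L^{-1})^*$. Hence twisting this operator by $\cO(\pm2e)$ adds
\begin{equation}\label{eq:d}
\C_0+\C_{\pm a}+\C_{\pm b}+\C_{\pm s}
\end{equation}
to its index. The untwisted index is $-4\C_0$. By Theorem \ref{thm:B}(4), a class on an iterated blow-up can be $G$-basic only if its component in $H^2(X)$ is $G$-basic.

We repeat the blow-up along the first coordinate axis. Put $P_0=P$. Let $e_i$ be the exceptional class obtained by blowing up $P_{i-1}$, and let $P_i$ be the point of the new curve on that axis. We call this a {\it tower} over $P$. At $P_i$ the tangent weights are $(a,b-ia)$, with sum $s_i=s-ia$. The structure $\hat W$ still has the weight $y$ there, and $\cO(e_1),\dots,\cO(e_i)$ have weight $a$.

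The numbers $s_n$ take every value in $\F_p$. So \eqref{eq:V} and Theorem \ref{thm:B}(4) give the following lemma, in which $w_P(L)$ is the weight of $L$ at $P$.

\begin{Lemma}\label{lem:tower}
Let $j\in\F_p$, and choose $n$ with $y+s_n=j$. Let $L$ be any equivariant line bundle on $X$. Replacing $W$ by $\hat W(2e_{n+1})$ multiplies the argument of $\Phi_{W\otimes L}$ by $x+w_P(L)+j$, and divides $Q_{W\otimes L}$ by the same factor. Replacing $W$ by $\hat W$ changes neither.
\end{Lemma}

The operation can be repeated, starting from $P_{n+1}$.

We may assume that the set in the assertion (1) is not empty. Its elements are $G$-basic and have nonnegative square.

\begin{Proposition}\label{prop:vertex}
Every $G$-basic class has square at most $0$. The convex hull of the $G$-basic classes of square $0$ is the convex hull in the assertion {\rm(1)}. Each vertex $v$ of it has a lift $W$ such that, with $\ind_GD_W=\sum k_j\C_j$,
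$$\Phi_W(f)=\SW_X(v)f(0),\qquad k_0=2,\qquad k_j+k_{-j}=0\quad(j\neq0).$$
\end{Proposition}
\begin{proof}
Let $v$ be a vertex of the convex hull of the $G$-basic classes of maximal square. We have $v^2\geq0$. The squares of $v+2\lambda$ and $v-2\lambda$ add up to $2v^2+8\lambda^2$, and the intersection form is even. Therefore
\begin{equation}\label{eq:ext}
v+2\lambda\text{ and }v-2\lambda\text{ are $G$-basic}\ \Longrightarrow\ \lambda=0\text{ or }\lambda^2\leq-2 .
\end{equation}

Choose a lift $W$, and write $\Phi=\Phi_W$ and $Q=Q_W$. Let $f_1,f_2\in\F_p[x]$ be products of monic linear factors. By Lemma \ref{lem:tower}, some blow-up of $X$ carries extensions $W_i$ of $W$ with invariants $\Phi_i=\Phi(f_i\,\cdot\,)$ and with $Q_{W_i}=Q_i:=Q/f_i$. Apply Theorem \ref{thm:rel} with $k=0$. By \eqref{eq:ext}, the only class with $\lambda^2\geq0$ and both invariants nonzero is $\lambda=0$. Hence
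\begin{equation}\label{eq:zero}
(\Phi_1\otimes\Phi_2)\left[\frac{(x_1-x_2-u)^4}{Q_1(x_2+u)\,Q_2(x_1-u)}\right]\ \text{ is a polynomial in $u$.}
\end{equation}

In Theorem \ref{thm:B}(3), let $J$ be the set of $j$ with $n_j\neq0$ and $k_j\geq2$. It is not empty. For $j\in J$, put
$$f^{(j)}=(x+j)^{k_j-2}\prod_{i\in J\setminus\{j\}}(x+i)^{k_i-1}.$$
Then $\Phi(f^{(j)}\,\cdot\,)$ is a nonzero multiple of the evaluation at $-j$. Suppose that $i\neq j$ are both in $J$, and take $f_1=f^{(i)}$, $f_2=f^{(j)}$. Then \eqref{eq:zero} is a nonzero multiple of
$$\frac{(j-i-u)^4}{Q_1(u-j)\,Q_2(-i-u)},$$
which has a double pole at $u=0$. So $J$ has one element. We change the lift so that $J=\{0\}$.

Suppose that $k_0\geq3$, and take $f_1=x^{k_0-3}$, $f_2=x^{k_0-2}$. Then $\Phi_2$ is a nonzero multiple of the evaluation at $0$, and $\Phi_1(f)=\alpha f'(0)+\beta f(0)$ with $\alpha\neq0$. At $x_2=0$, the bracket in \eqref{eq:zero} is $(x_1-u)^2u^{-3}$ times a function which is regular and nonzero at $x_1=u=0$. Since $p$ is odd, applying $\Phi_1$ gives a double pole at $u=0$. Hence $k_0=2$.

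Now $\Phi$ is a nonzero multiple of the evaluation at $0$, so $\Phi(1)\neq0$. By Theorem \ref{thm:B}(1), $v^2=0$ and $\Phi(1)\equiv\SW_X(v)$. This proves the first two statements. Finally, take $f_1=f_2=1$. Then $u^4/(Q(u)Q(-u))$ is a polynomial. Its degree is $0$, because $\sum k_j=2$. So it is a nonzero constant, and $k_j+k_{-j}=0$ for $j\neq0$.
\end{proof}

We now prove that this lift $W$ is adapted. With the above notation at a fixed point $P$, we have to show that $y(y+s)=0$.

Choose $n$ with $y+s_n=0$, and take the tower with exceptional classes $e_1,\dots,e_{n+1}$. We apply Theorem \ref{thm:rel} with
$$W_1=\hat W(2e_{n+1}),\qquad W_2=\hat W(e_{n+1}),\qquad k=1 .$$
By \eqref{eq:ext}, the only classes with $\lambda^2\geq-1$ which can have both invariants nonzero are $0$ and $\pm e_i$.

For $\lambda=0$ and $\lambda=e_{n+1}$, the argument of $\Phi_1^\lambda$ acquires the factor $x+y+s_n=x$ by \eqref{eq:V}. So $\Phi_1^\lambda=0$. For $\lambda=-e_{n+1}$, we have $\Phi_2^\lambda=0$ for the same reason. In particular, the hypothesis of Theorem \ref{thm:rel} holds.

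Let $1\leq i\leq n$, and take $L_1=L_2^{-1}=\cO(\pm e_i)$. The tangent weights at $P_{i-1}$ are $(a,s_i)$. By \eqref{eq:V} and \eqref{eq:d}, the ingredients of \eqref{eq:Y} are as follows.
$$
\begin{array}{c|c|c}
 & \lambda=e_i & \lambda=-e_i\\ \hline
\Phi_1^\lambda,\ \Phi_2^\lambda & a\Phi,\ y\Phi & -ay\Phi,\ \Phi\\
Q/Q_{W_1\otimes L_2} & (x+y)(x-a) & x+a\\
Q/Q_{W_2\otimes L_1} & 1 & x+y\\
x^4Q_{\mathfrak d} & x(x+a)(x+s_i)(x+s_{i-1}) & x(x-a)(x-s_i)(x-s_{i-1})
\end{array}
$$
Let $C$ be the nonzero constant $\SW_X(v)^2u^4/(Q(u)Q(-u))$. We obtain
$$Y_{e_i}(u)=Y_{-e_i}(-u)=C\,\frac{ay(u+y)}{u(u-s_{i-1})(u-s_i)} .$$
Put $h(t)=y(y+t)/(u^2-t^2)$. Since $a=s_{i-1}-s_i$,
$$Y_{e_i}+Y_{-e_i}=\frac{2Cay\,\{u^2+y(s_{i-1}+s_i)+s_{i-1}s_i\}}{(u^2-s_{i-1}^2)(u^2-s_i^2)}=2C\{h(s_{i-1})-h(s_i)\}.$$
The sum over $i$ telescopes, and $h(s_n)=0$. So Theorem \ref{thm:rel} says that $2Cy(y+s)/(u^2-s^2)$ is a polynomial. Hence $y(y+s)=0$, and the assertion (1) follows.

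\section{The proof of the assertion (2)}\label{sec:proof2}

\subsection*{The manifolds}
The $K3$ surface is the fiber sum of two rational elliptic surfaces. It contains a neck $T^3\times[0,1]$, whose two complementary pieces are simply connected. The image $\Lambda$ of $H_2(T^3;\Z)$ is a primitive isotropic sublattice of rank $3$. Each piece contains an $E_8$-plumbing, and $\Lambda^\perp/\Lambda\cong E_8\oplus E_8$, with the negative definite form. We identify $H_2$ with $H^2$.

\begin{Lemma}\label{lem:poly}
There are arbitrarily large families of pairwise non-proportional primitive vectors $T_i\in\Lambda$, and integers $g_i\geq1$, such that the polytope $\Pi=\sum_i[-2g_iT_i,2g_iT_i]$ has the following properties.
\begin{enumerate}
\item[(a)] $T_1,T_2,T_3$ is a basis of $\Lambda$, and $\pm1$ are the only automorphisms of $\Lambda$ which preserve $\Pi$.
\item[(b)] For $p=3,5,7$, any two distinct elements of $\Lambda/p\Lambda$ are the residues of the ends of an edge of the form $[m-2T_i,m+2T_i]$.
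\item[(c)] For $p\geq11$, any nonzero homomorphism $\Lambda\to\F_p$ takes at least $10$ values on the $T_i$ with $g_i=1$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Identify $\Lambda$ with $\Z^3$. Let $T_1,T_2,T_3$ be the standard basis and $T_4=(1,1,1)$, with $g_i=i+1$ for $i\leq4$. All other $g_i$ will be $1$. The edges parallel to $T_i$ have lattice length $4g_i$. So a symmetry of $\Pi$ preserves the first four lines, and (a) follows. For (c), include the vectors $(1,j,0)$, $(0,1,j)$ and $(j,0,1)$ for $2\leq j\leq11$.

For (b), choose a finite sequence in $\Lambda/105\Lambda$, with terms nonzero modulo $3$, $5$ and $7$, such that the following holds for each of these primes. The walk whose steps are $-4$ times the terms traverses every edge of the complete graph on $\Lambda/p\Lambda$. This property does not depend on the starting point.

The primitive vectors with any one of these residues have dense directions. So we can lift the sequence to primitive vectors $(t_1,t_2,t_3)$ with $t_1>0$, whose slopes $t_2/t_1$ increase within an interval containing the slope of no other $T_i$. Consider the linear form $t_2-\vartheta t_1+\delta t_3$, for a fixed small $\delta>0$. As $\vartheta$ runs through the interval, the vertex at which it is maximal moves along edges of $\Pi$ with the prescribed steps. This proves (b). Further vectors can be added with slopes outside the interval.
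\end{proof}

Represent each $T_i$ by a linear torus in its own level $T^3\times\{t\}$ of the neck. Let $X$ be the result of knot surgery on these disjoint tori, using the $(2,2g_i+1)$ torus knot on $T_i$. Its Alexander polynomial is $\Delta_i(t)=t^{g_i}-t^{g_i-1}+\dots+t^{-g_i}$.

The fundamental group of each surgered layer of the neck is normally generated by that of either boundary $T^3$. So at each stage the manifold and the complement of the next torus are simply connected. By the knot surgery theorem \cite{FS2}, \cite[Lecture 3]{FS3}, $X$ is a homotopy $K3$ surface, its intersection form is identified with that of $K3$, and
\begin{equation}\label{eq:SW}
\SW_X=\prod_i\Delta_i(\exp 2T_i).
\end{equation}
The basic classes lie in $2\Lambda$ and have convex hull $\Pi$. Along an edge parallel to $T_i$, the coefficients of $\SW_X$ are those of $\Delta_i$, so they are all $\pm1$. The number of edge directions of $\Pi$ is a diffeomorphism invariant. Hence we obtain infinitely many smooth structures.

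Suppose now that $G=\Z/p$ acts smoothly and nontrivially on $X$. We seek a contradiction. The generator $g$ preserves the orientation, since $\Sign(X)\neq0$. It preserves $\Pi$, so it acts on $\Lambda$ by $\pm1$. Orthogonal projection identifies $\Lambda\otimes\R$ with $H^+(X;\R)$. If $g$ acted by $-1$, it would reverse the orientation of $H^+$, and then $\SW_X(0)=-\SW_X(0)$. But $\SW_X(0)$ is odd by \eqref{eq:SW}. Therefore {\it $G$ acts trivially on $\Lambda$ and on $H^+(X;\R)$}.

\subsection*{A lemma on weights}
Suppose that the $G$-module $H^2(X;\Z)$ has $\tau$ trivial, $\gamma$ cyclotomic and $\rho$ regular summands. The invariant lattice $I$ has discriminant $\pm p^\rho$. We use the following result, with Betti numbers taken mod $p$.

\begin{Theorem}[{\cite[2.4, 2.6]{E2}}]\label{thm:E}
If $X^G\neq\emptyset$, then $b_0(X^G)+b_2(X^G)=\tau+2$ and $b_1(X^G)=\gamma$. A fixed surface which is null-homologous is the whole fixed set.
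\end{Theorem}

A class $\lambda\in I$ comes from an equivariant line bundle, unique up to a character. For $P,Q\in X^G$, the difference of its weights defines a homomorphism $\ell_{PQ}=w_P-w_Q\colon I\to\F_p$.

\begin{Lemma}\label{lem:lat}
Suppose that $X^G\neq\emptyset$, that every $\ell_{PQ}$ vanishes on $\Lambda$, and that every fixed surface is orthogonal to $\Lambda$. Then $\rho\geq6$. Moreover $I'=(\Lambda^\perp/\Lambda)^G$ has rank $16-(p-1)(\rho+\gamma)$ and discriminant $\pm p^{\rho-6}$.
\end{Lemma}
\begin{proof}
Each $\lambda\in\Lambda$ lifts to a class in $H^2_G(X;\Z)$ which restricts to zero on $X^G$. By the localization theorem, its product with a lift of any $\lambda'\in I$ is annihilated by a power of $\epsilon$. Integrating over $X$, we get $\lambda\cdot\lambda'\equiv0\bmod p$.

Thus the image of $I$ in $\Lambda^*$ is contained in $p\Lambda^*$. Taking sums over orbits shows that it equals $p\Lambda^*$, which has index $p^3$. Since $H^1(G;\Lambda)=0$, we have $I'=(I\cap\Lambda^\perp)/\Lambda$. Hence $|\operatorname{disc}I|=p^6|\operatorname{disc}I'|$ and $\operatorname{rank}I'=\operatorname{rank}I-6$.
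\end{proof}

\subsection*{The case $p=2$}
By J.~Bryan \cite[\S4.2]{Br}, a smooth involution of a homotopy $K3$ surface which acts trivially on $H^+$ has exactly $8$ fixed points, and it lifts to an involution of the spin structure. For $\lambda\in\Lambda$, the $G$-spin theorem gives the index $k_0\C_0+k_1\C_1$ of the class $2\lambda$:
$$k_0+k_1=2,\qquad k_0-k_1=\frac14\sum_{P\in X^G}\varepsilon_P(-1)^{w_P(\lambda)}.$$
The signs $\varepsilon_P$ do not depend on $\lambda$.

F.~Fang's theorem \cite{F} says that $\SW_X(2\lambda)$ is even if $k_0,k_1\leq1$. So if $\SW_X(2\lambda)$ is odd, the eight terms of the sum are equal. Apply this to two consecutive basic classes on an edge parallel to $T_i$. We get $\ell_{PQ}(T_i)=0$ for all $P,Q$. Thus Lemma \ref{lem:lat} applies. Theorem \ref{thm:E} gives $(\tau,\gamma,\rho)=(6,0,8)$. So $I'\subset E_8\oplus E_8$ has rank $8$ and discriminant $4$.

If $g$ exchanged the two copies of $E_8$, the discriminant would be $2^8$. So $g$ preserves each copy. The invariant lattice of the $i$-th copy has discriminant $2^{a_i}$, where $a_i$ is the rank modulo $2$ of the form $\lambda\cdot(1+g)\lambda'$ on that copy.

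This form is alternating. Indeed, $\lambda^2$ is even. Also $\lambda\cdot g\lambda$ is even, because a generic surface misses the fixed points, and $g$ permutes its intersections with its image freely. So $a_1$ and $a_2$ are even. Since $a_1+a_2=2$, one of them is $0$.

On the corresponding copy, $g\equiv1\bmod2$. That copy is then the orthogonal sum of the two eigenlattices, so $g=\pm1$ on it. As $I'$ has rank $8$, we must have $g=\mp1$ on the other copy. Then $I'$ is unimodular, a contradiction.

\subsection*{The case of odd $p$}
The vertices of $\Pi$ have invariant $\pm1$. So $\Pi$ is the convex hull in the assertion (1). For each vertex $v$, we use the adapted lift given by Proposition \ref{prop:vertex}. Let $z_P(v)=\pm s_P$ be the weight of its determinant at $P$. Then
\begin{equation}\label{eq:ell}
\ell_{PQ}(v)=z_P(v)-z_Q(v)\in\{\pm s_P\pm s_Q\}.
\end{equation}
We will verify the hypotheses of Lemma \ref{lem:lat}.

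For a component $F$ of $X^G$, let $\sigma_F$ be its contribution to the $G$-signature formula. It is real. Adding the Lefschetz and $G$-signature formulas gives
\begin{equation}\label{eq:eight}
\sum_F(\chi(F)+\sigma_F)=2+2\operatorname{tr}(g|_{H^+})=8 .
\end{equation}

Let $W$ be any adapted lift. Along each $F$, a line of fixed vectors in $W^+$ defines an invariant complex structure on $TX$. For this structure, $W$ is the canonical $\Spin^c$-structure twisted by a line bundle of weight $0$. On a fixed surface $\Sigma$, with the resulting orientation, this line bundle has degree
$$\delta_\Sigma=\tfrac12\{c_1(W)\cdot\Sigma-\chi(\Sigma)-\Sigma^2\}.$$
The local contributions to $\ind_gD_W$ are those of the holomorphic Lefschetz formula. Their real parts are $(\chi(F)+\sigma_F)/4$, plus $\delta_\Sigma/2$ in the case of a surface. Hence
\begin{equation}\label{eq:re}
\operatorname{Re}\ind_gD_W=2+\tfrac12\sum_\Sigma\delta_\Sigma .
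\end{equation}

\begin{Lemma}\label{lem:surf}
Every fixed surface $\Sigma$ is orthogonal to $\Lambda$ and has $\Sigma^2=-\chi(\Sigma)$.
\end{Lemma}
\begin{proof}
For a vertex $v$, Proposition \ref{prop:vertex} and \eqref{eq:re} give $\sum\delta_\Sigma=0$. We claim that every $\delta_\Sigma$ is zero. If some $\Sigma$ is null-homologous, it is the only term, by Theorem \ref{thm:E}. Otherwise it is enough to prove
$$\Sigma^2+|v\cdot\Sigma|\leq-\chi(\Sigma).$$
For positive genus this is the adjunction inequality \cite{KM,MST,OS}, since $X$ has simple type. For a homologically nontrivial sphere, \cite[Theorem 1.3]{FS1} says that either the inequality holds or one of $v\pm2\Sigma$ is basic. In the second case $\Sigma\in\Lambda$, and repeated application of the same theorem gives infinitely many basic classes. This proves the claim.

Thus $|v\cdot\Sigma|=-\chi(\Sigma)-\Sigma^2$ for all vertices $v$. By Lemma \ref{lem:poly}(b), a nonzero linear form on $\Lambda$ takes at least three values on the vertices. So $\Sigma\perp\Lambda$, and the lemma follows.
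\end{proof}

\begin{Lemma}\label{lem:const}
Every $\ell_{PQ}$ vanishes on $\Lambda$.
\end{Lemma}
\begin{proof}
By \eqref{eq:ell}, $\ell_{PQ}$ takes at most four values on the vertices. For $p=5,7$, the lemma follows from Lemma \ref{lem:poly}(b). The differences of these values lie in $\{0,\pm2s_P\}+\{0,\pm2s_Q\}$. So $\ell_{PQ}$ takes at most nine values on the edge vectors $4T_i$ with $g_i=1$. For $p\geq11$, the lemma follows from Lemma \ref{lem:poly}(c).

Let $p=3$. The vertices cover $\Lambda/3\Lambda$. If $s_P=0$ for all $P$, we are done by \eqref{eq:ell}. If $s_P\neq0=s_Q$, then $\ell_{PQ}$ vanishes at no vertex, which is impossible. So we may assume that $s_P\neq0$ for all $P$. Suppose that $\ell_{PQ}\neq0$ on $\Lambda$.

By Lemma \ref{lem:poly}(b), there is an edge with ends $v=m+2T$ and $v'=m-2T$ such that $T$ is primitive, $m\in3\Lambda$ and $\ell_{PQ}(v)\neq0$. We may assume that $z_P(v)=1$ and $z_Q(v)=-1$. The function $z(v)+z(v')$ is constant on $X^G$, and $z(v')$ is nowhere zero. Hence $z(v')=-z(v)$.

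The three lifts of $m$ have constant determinant weights $z=1,-1,0$. The first two are adapted. By \eqref{eq:re} and Lemma \ref{lem:surf}, the trivial representation has multiplicity $2$ in the index of each of them. For the third lift the multiplicity is therefore $-2$. For any equivariant $\Spin^c$-structure, we regard $z_P$ as the linear function $2x+w_P(\det W^+)$ of $x$. Then Theorem \ref{thm:B}(3) shows that the invariant of $m$ is a combination of the evaluations at $z_P=z_Q=1$ and at $z_P=z_Q=-1$.

Let $W$ be a lift of $m$. Use Lemma \ref{lem:tower} at $P$ and at $Q$ to obtain an extension $W_1$ of $W$ which multiplies the arguments of the invariants by $(z_P+1)(z_Q-1)$, up to a unit. Put $W_2=\hat W$, and apply Theorem \ref{thm:rel} with $k=0$.

Suppose that $\lambda^2\geq0$ and that both invariants are nonzero. Proposition \ref{prop:vertex} shows that $\lambda$ has no exceptional component, that $\lambda^2=0$, and that $m\pm2\lambda\in\Pi$. Since $m$ is the midpoint of an edge, $\lambda$ is $0$, $T$ or $-T$. The factor $(z_P+1)(z_Q-1)$ annihilates the invariants of $m$ and $v'$, but not that of $v$. So only $\lambda=T$ remains, and $Y_T$ must be a polynomial.

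Choose $L_1,L_2$ so that $W\otimes L_1$ and $W\otimes L_2$ are the adapted lifts of $v$ and $v'$. Then $L_1\otimes L_2^{-1}$ has weight $\pm1$ on every fixed component of $X$, and degree $0$ on every fixed surface. The virtual dimension of $\mathfrak d$ is $-4$. By \eqref{eq:eight}, the trace of $g$ on $\mathfrak d$ has real part $-\frac12\cdot(-\frac12)\cdot8=2$. So $\C_0$ has multiplicity $0$ in $\mathfrak d$, and $Q_{\mathfrak d}(-u)$ is regular and nonzero at $u=0$.

The functions $Q$ of $v$ and $v'$ each have a double zero at $0$. The two towers remove only two linear factors from the denominator of \eqref{eq:Y}. Hence $Y_T$ has a pole at $u=0$, a contradiction.
\end{proof}

Now Lemma \ref{lem:lat} gives $\rho\geq6$ and $(p-1)(\rho+\gamma)\leq16$. So $p=3$ and $\gamma\leq2$. If $\rho+\gamma=6$, then $I'$ is an even definite unimodular lattice of rank $4$, which does not exist. Thus $\rho+\gamma\geq7$, and
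$$\Sign(g,X)=-16+3(\rho+\gamma)\geq5 .$$

On the other hand, Theorem \ref{thm:E} shows that there are at most $\tau+2=24-3\rho-2\gamma\leq4$ isolated fixed points, and that every fixed surface has genus at most $1$. In the $G$-signature formula, a point contributes $\pm\frac13$. A surface contributes $\frac43\Sigma^2$, which is at most $0$ by Lemma \ref{lem:surf}. Hence $\Sign(g,X)\leq\frac43$. This contradiction completes the proof of the assertion (2).

\begin{thebibliography}{99}
\bibitem{B1} D.~Baraglia, {\it Equivariant Seiberg-Witten theory}, arXiv:2406.00642.
\bibitem{B2} D.~Baraglia, {\it Cyclic group actions on K3 surfaces and almost complex structures}, arXiv:2611.22154.
\bibitem{Br} J.~Bryan, {\it Seiberg-Witten theory and $\Z/2^p$ actions on spin 4-manifolds}, Math. Res. Lett. {\bf 5} (1998).
\bibitem{CK} W.~Chen and S.~Kwasik, {\it Symmetries and exotic smooth structures on a K3 surface}, J. Topol. {\bf 1} (2008).
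\bibitem{D} S.~K.~Donaldson, {\it The orientation of Yang-Mills moduli spaces and 4-manifold topology}, J. Differential Geom. {\bf 26} (1987).
\bibitem{E1} A.~L.~Edmonds, {\it Construction of group actions on four-manifolds}, Trans. Amer. Math. Soc. {\bf 299} (1987).
\bibitem{E2} A.~L.~Edmonds, {\it Aspects of group actions on four-manifolds}, Topology Appl. {\bf 31} (1989).
\bibitem{F} F.~Fang, {\it Smooth group actions on 4-manifolds and Seiberg-Witten invariants}, Internat. J. Math. {\bf 9} (1998).
\bibitem{FL1} P.~Feehan and T.~Leness, {\it PU(2) monopoles. I: Regularity, Uhlenbeck compactness, and transversality}, J. Differential Geom. {\bf 49} (1998).
\bibitem{FL2} P.~Feehan and T.~Leness, {\it PU(2) monopoles and links of top-level Seiberg-Witten moduli spaces}, J. Reine Angew. Math. {\bf 538} (2001).
\bibitem{FS1} R.~Fintushel and R.~Stern, {\it Immersed spheres in 4-manifolds and the immersed Thom conjecture}, Turkish J. Math. {\bf 19} (1995).
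\bibitem{FS2} R.~Fintushel and R.~Stern, {\it Knots, links, and 4-manifolds}, Invent. Math. {\bf 134} (1998).
\bibitem{FS3} R.~Fintushel and R.~Stern, {\it Six lectures on four 4-manifolds}, IAS/Park City Math. Ser. {\bf 15}, Amer. Math. Soc., 2009.
\bibitem{HW} A.~Haydys and T.~Walpuski, {\it A compactness theorem for the Seiberg-Witten equation with multiple spinors in dimension three}, Geom. Funct. Anal. {\bf 25} (2015).
\bibitem{K} P.~B.~Kronheimer, {\it Four-manifold invariants from higher-rank bundles}, J. Differential Geom. {\bf 70} (2005).
\bibitem{KM} P.~B.~Kronheimer and T.~S.~Mrowka, {\it The genus of embedded surfaces in the projective plane}, Math. Res. Lett. {\bf 1} (1994).
\bibitem{LN} X.~Liu and N.~Nakamura, {\it Pseudofree $\Z/3$-actions on K3 surfaces}, arXiv:math/0604317.
\bibitem{MST} J.~Morgan, Z.~Szab\'o and C.~H.~Taubes, {\it A product formula for the Seiberg-Witten invariants and the generalized Thom conjecture}, J. Differential Geom. {\bf 44} (1996).
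\bibitem{NY} H.~Nakajima and K.~Yoshioka, {\it Instanton counting on blowup. I}, Invent. Math. {\bf 162} (2005).
\bibitem{OT} Ch.~Okonek and A.~Teleman, {\it Quaternionic monopoles}, Comm. Math. Phys. {\bf 180} (1996).
\bibitem{OS} P.~Ozsv\'ath and Z.~Szab\'o, {\it The symplectic Thom conjecture}, Ann. of Math. {\bf 151} (2000).
\bibitem{PT} V.~Pidstrigach and A.~Tyurin, {\it Localisation of the Donaldson's invariants along Seiberg-Witten classes}, arXiv:dg-ga/9507004.
\bibitem{P} V.~Puppe, {\it Do manifolds have little symmetry?}, arXiv:math/0606714.
\bibitem{T} C.~H.~Taubes, {\it The Seiberg-Witten invariants and symplectic forms}, Math. Res. Lett. {\bf 1} (1994).
\end{thebibliography}
\end{document}
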